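\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}\def\T{\mathbb T}\def\D{\mathbb D}\def\E{\mathbb E}
\def\M{\mathcal M}\def\RT{\mathcal R}\def\PP{\mathcal P}
\def\one{\mathbf 1}\def\ls{\lesssim}\def\ep{\varepsilon}

\begin{document}

\title{\bf\Large The Return Times Theorem along Polynomial Orbits
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 37A30;
Secondary 42B25.
\endgraf {\it Key words and phrases.} Return times theorem, polynomial ergodic
average, Carleson operator, variation norm, multi-frequency maximal operator.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}
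\begin{center}
\begin{minipage}{12cm}
{\small {\bf Abstract}\quad Let $(X,\mu,T)$ be a measure-preserving system and
$f\in L^p(X)$ with $p\in(1,\infty]$. It is proved that almost every $x\in X$ has
the following property. For all commuting measure-preserving transformations
$S_1,\dots,S_k$ of any probability space $Y$, all integer polynomials
$P_1,\dots,P_k$ and all $g\in L^2(Y)$, the averages
$$\frac1N\sum_{n=1}^Nf(T^nx)\,g\big(S_1^{P_1(n)}\cdots S_k^{P_k(n)}y\big)$$
converge for almost every $y\in Y$. The same holds for $g\in L^q(Y)$ when
$\frac1p+\frac2q<2$. A variational inequality is also established, in which the
supremum over $Y$, the transformations, the polynomials of a given degree and $g$
is taken inside the $L^p(X)$ norm.}
\end{minipage}
\end{center}

\section{Introduction}

Let $T$ be an invertible measure-preserving transformation of a probability space
$(X,\mu)$. Let $S_1,\dots,S_k$ be commuting invertible measure-preserving
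transformations of a $\sigma$-finite space $(Y,\nu)$, and let $P_1,\dots,P_k$ be
polynomials with integer coefficients. The \emph{return times averages} along this
polynomial orbit are
\begin{equation}\label{avg}
A_N(f,g)(x,y):=\frac1N\sum_{n=1}^Nf(T^nx)\,
g\big(S_1^{P_1(n)}\cdots S_k^{P_k(n)}y\big),\quad N\in\mathbb N.
\end{equation}
We call $\D\subset(0,\infty)$ \emph{lacunary} if each interval $[t,2t]$ contains at
most a fixed number $\Lambda$ of its points. For a sequence $(c_N)_{N\in\D}$, put
$$\|c_N\|_{V^s}:=\sup_N|c_N|+\sup_{N_0<\dots<N_J}
\Big(\sum_j|c_{N_j}-c_{N_{j-1}}|^s\Big)^{1/s}.$$
Given a degree $d$ and a lacunary set $\D\subset\mathbb N$, the corresponding
\emph{return times operator} is
\begin{equation}\label{RT}
\RT f(x):=\sup\big\|\,\|A_N(f,g)(x,\cdot)\|_{V^s}\big\|_{L^2(Y)}.
\end{equation}
The supremum runs over all $Y$, $k$ and $S_i$, all $P_i$ of degree at most $d$, and
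all $g$ with $\|g\|_{L^2(Y)}\le1$.

For a fixed second system and a fixed $g$, the convergence of \eqref{avg} for almost
every pair $(x,y)$ follows from the polynomial ergodic theorem on $X\times Y$. The
return times problem asks for one null set in $X$ that works for every second
system. Our main result provides it.

\begin{theorem}\label{thm1}
Let $p\in(1,\infty]$ and $f\in L^p(X)$. There is a set $X_0\subset X$ of full
measure such that the following holds for every $x\in X_0$. For every probability
space $Y$, all $S_1,\dots,S_k$ and $P_1,\dots,P_k$ as above, every
$q\in(1,\infty]$ with
$$\frac1p+\frac2q<2$$
and every $g\in L^q(Y)$, the limit $\lim_{N\to\infty}A_N(f,g)(x,y)$ exists for
almost every $y\in Y$.
\end{theorem}

It rests on the following bound for the operator \eqref{RT}.

\begin{theorem}\label{thm2}
Let $p\in(1,\infty)$ and $d\in\mathbb N$. There is a finite $s=s(p,d)$ such that,
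for every lacunary $\D\subset\mathbb N$ and every $f\in L^p(X)$,
$$\|\RT f\|_{L^p(X)}\le C\|f\|_{L^p(X)},$$
where $C$ depends only on $p$, $d$ and $\Lambda$.
\end{theorem}

We write $a\ls b$ for $a\le Cb$, where $C$ may depend on $d$, $\Lambda$ and the
exponents in use. The constants $C_0,C_1,C_2$ depend only on $d$. We set
$e(t):=e^{2\pi it}$ and denote by $\|t\|$ the distance from $t$ to $\Z$. An interval
$I$ means an interval of integers, and $|I|$ is its cardinality.

\begin{remark}\label{rem1}
It suffices to treat the moment curve $\Gamma(n):=(n,n^2,\dots,n^d)$. Indeed, if
$P_i(n)=\sum_jc_{ij}n^j$, we replace the transformations by
$\prod_iS_i^{c_{ij}}$, $1\le j\le d$, and absorb the constant terms into $g$. Thus
the orbit is $S^{\Gamma(n)}y$ for an action $(S^h)_{h\in\Z^d}$.
\end{remark}

\begin{remark}\label{rem2}
Theorem \ref{thm1} covers, for example,
\begin{enumerate}
\item[(i)] the averages of $f(T^nx)g(S^{n^2}y)$;
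\item[(ii)] the averages of $f(T^nx)g(S_1^nS_2^{n^2}y)$, in which the linear parts
of the two orbits can resonate;
\item[(iii)] the averages of $f(T^nx)g(S_{P(n)}y)$, where $(S_t)_{t\in\mathbb R}$ is
a measure-preserving flow and $P$ is a real polynomial.
\end{enumerate}
\end{remark}

\begin{remark}\label{rem3}
The range of exponents contains all pairs with $p>1$ and $q\ge2$. The restriction
$q>1$ is necessary, by the counterexample of Buczolich and Mauldin \cite{BM} for the
squares. We do not claim that the condition $\frac1p+\frac2q<2$ is sharp. The orbit
in the first system is linear throughout; weights such as $f(T^{n^2}x)$ are not
treated.
\end{remark}

\begin{remark}\label{rem4}
The form of Theorem \ref{thm2} was suggested by, and its proof has parallels in,
the work of Yu and Li \cite{YL} on Hilbert
transforms along variable curves $(t,u(x_1)\gamma(t))$, which builds on
\cite{GHLR,SW}. They prove an estimate in which a supremum over curves stands
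between the norms in the two variables, as it does in Theorem \ref{thm2}. They pass
to frequencies in the second variable and cut the scales at a threshold $n_l(x_1)$
depending on both the point and the frequency. Below the threshold the phase is
frozen. The remaining pieces are summed by setting a geometric gain, obtained by a
$TT^*$ argument, against a slowly growing loss.

In \cite{YL} the phase is always frozen at zero. For \eqref{avg} this is impossible,
since $f$ may correlate with any polynomial phase. We use almost orthogonality to
find, for most $x$, a list of at most $2^{Cl}$ phases that account for all
correlations larger than $2^{-l}$. Our threshold $n_l(x,\theta)$, defined in
\eqref{nl}, is the scale below which $\theta$ can be compared with a member of this
list. The main difficulty is that the range between two consecutive thresholds may
contain arbitrarily many scales. Lemma \ref{lem2} shows that averages which stay
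small on such a range usually have small variation there. This supplies the
geometric gain.

Two further ideas are borrowed. Sorting phases by the size of the correlation and
removing exceptional sets goes back to Carleson \cite{C}. Applying a multi-frequency
maximal inequality to return times is due to Bourgain \cite{B1,B2}; see also
\cite{DLTT,NOT}.
\end{remark}

We now compare the theorems with earlier work. First, if all $P_i$ are linear,
Theorem \ref{thm1} for bounded functions is Bourgain's return times theorem
\cite{B1}. Other proofs were given by Bourgain, Furstenberg, Katznelson and Ornstein
in the appendix to \cite{B2}, and by Rudolph \cite{R}. Demeter, Lacey, Tao and Thiele
\cite{DLTT} reached the range $p>1$, $q\ge2$, and Demeter \cite{D} reached
$\frac1p+\frac1q<\frac32$. For linear orbits, therefore, our range is not new.
Polynomial versions of the theorem are among the open questions in the survey of
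Assani and Presser \cite{AP}.

Second, if $f\equiv1$, we recover Bourgain's polynomial ergodic theorem \cite{B2};
see Mirek and Trojan \cite{MT} for commuting transformations and all $q>1$. Eisner
and Krause \cite{EK} studied polynomial averages twisted by deterministic weights.
If instead the $S_i$ are rotations and $g$ is a character, we recover Lesigne's
polynomial Wiener--Wintner theorem \cite{L}. Becker, Jamneshan and Thiele \cite{BJT}
recently made that theorem quantitative. Theorem \ref{thm1} unites these two results
with the return times theorem.

The closest work on bilinear polynomial averages is that of Kosz, Mirek, Peluse, Wan
and Wright \cite{K}, on commuting transformations with iterates of distinct degrees.
We expect that the case $k=1$, $\deg P_1\ge2$, $\frac1p+\frac1q<1$ of Theorem
\ref{thm1} can also be extracted from their variational estimates. Those estimates,
like the discrete Stein--Wainger theorem of Krause and Roos \cite{KR}, exclude the
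resonance in Remark \ref{rem2}(ii). To our knowledge, Theorem \ref{thm1} for general
polynomial orbits is new even for bounded $f$ and $g$.

Section \ref{s21} contains three lemmas, and Section \ref{s22} uses them to prove
Theorem \ref{thm2}. In Section \ref{s31} we derive a maximal inequality for
$q\le2$. Theorem \ref{thm1} is completed in Section \ref{s32}.

\section{Proof of Theorem \ref{thm2}}

\subsection{Some lemmas}\label{s21}

Lemma \ref{lem1} produces the list of phases. Lemma \ref{lem2} controls the averages
of $f$ modulated by one of them. Lemma \ref{lem3} allows us to handle all the phases
together at a small cost.

For $h:\Z\to\mathbb C$, let $\M h$ be the centered Hardy--Littlewood maximal
function, and put
$$a_Nh(x):=\frac1N\sum_{n=1}^Nh(x+n),\qquad
\sigma_Nh(x):=\frac1N\max_{J\subset[x-N,x+N]}\Big|\sum_{z\in J}h(z)\Big|,$$
where $J$ runs over intervals. The mean over $J$ is written $\E_J$. Dyadic intervals
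are the sets $[2^km,2^k(m+1))\cap\Z$ with $k\ge0$. On $\T^d$ we use the metric given
by
$$\rho(\theta):=\max_{1\le j\le d}\|\theta_j\|^{1/j}<1.$$
For a real polynomial $Q$ of degree at most $d$, define $\theta_Q(x)\in\T^d$ by
$Q(x+n)=Q(x)+\theta_Q(x)\cdot\Gamma(n)$. The binomial theorem shows that
\begin{equation}\label{shift}
\rho(\theta_Q(x_0))\le\delta\quad\Longrightarrow\quad
\rho(\theta_Q(x))\ls\delta(1+\delta|x-x_0|)^d.
\end{equation}

We use the Fefferman--Stein vector-valued and sharp function inequalities and the
dyadic square function inequality (see \cite{S}), together with three other facts.

\begin{enumerate}
\item[(F1)] For $r\in(2,\infty)$ and $b\in(1,\infty)$, we have
$\big\|\,\|a_Nh\|_{V^r}\big\|_{\ell^b}\ls\|h\|_{\ell^b}$, with $N$ running over
$\mathbb N$; see \cite{B2,JKRW}.
\item[(F2)] There is $C=C(d)$ such that, if $0<\gamma\le\frac12$ and
$|\frac1N\sum_{n=1}^Ne(\theta\cdot\Gamma(n))|\ge\gamma$, then
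$\rho(\theta-a/v)\le\gamma^{-C}/N$ for some $a\in\Z^d$ and some integer
$1\le v\le\gamma^{-C}$. This is the inverse form of Weyl's inequality; see
\cite[Proposition 4.3]{GT}.
\item[(F3)] If $F_1,\dots,F_K\in L^2$ satisfy $\|F_1\|_2\le B$ and
$\sum_u\|F_{j_{u+1}}-F_{j_u}\|_2^2\le B^2$ for every increasing sequence $(j_u)$,
then $\|\max_j|F_j|\|_2\ls B\log(2K)$. This is the Rademacher--Menshov inequality.
\end{enumerate}

For $f:\Z\to\mathbb C$, let $\sigma_N(x,\theta):=\sigma_N(fe(Q))(x)$, where $Q$ is
any polynomial with $\theta_Q(x)=\theta$. The choice of $Q$ does not matter.

\begin{lemma}\label{lem1}
There is $C_0\ge1$ with the following property. Let $f:\Z\to\mathbb C$ have finite
support, $|f|\le1$, and $0<\ep\le\frac12$. Then there is a finite family of pairs
$(I,Q)$, each consisting of an interval and a polynomial of degree at most $d$, such
that $\sum|I|\le\ep^{-C_0}\|f\|_1$ and, whenever $\sigma_N(x,\theta)>\ep$, some pair
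satisfies
$$[x-N,x+N]\subset I\qquad\text{and}\qquad
\rho(\theta-\theta_Q(x))\le\ep^{-C_0}/N.$$
\end{lemma}

\begin{proof}
Let $\alpha:=\ep/6$ and $B:=\lceil6\alpha^{-2}\rceil$. Only finitely many dyadic
intervals $J$ have $\E_J|f|>\alpha$. Go through them in order of nonincreasing
length. At $J$, keep choosing pairs $(J,Q)$ as long as there is a $Q$ such that
$|\E_Jfe(Q)|>\alpha$ and
$$|\E_Je(Q-Q')|\le1/B\quad\text{for every earlier pair $(J',Q')$ with }J'\supset J.$$
The process stops at each $J$ by the compactness of $\T^d$.

The \emph{rank} of $(J,Q)$ is the number of earlier pairs with $J'\supset J$. The
pairs whose intervals contain a given point have ranks $0,1,2,\dots$ in the order of
their choice. For $u\ge0$, let $\Omega_u$ be the union of the intervals of rank $uB$.
Let $Z_u$ be the sum of $|J|$ over the pairs with rank in $[uB,(u+1)B)$. These
intervals lie in $\Omega_u$, and $B|\Omega_{u+1}|\le Z_u$.

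Let $h$ be the sum of $\zeta_{J,Q}\one_Je(Q)$ over the same pairs, with unimodular
$\zeta_{J,Q}$ chosen so that $\sum_zf(z)h(z)\ge\alpha Z_u$. Each pair meets fewer
than $B$ earlier pairs in this sum, so $\|h\|_2^2\le3Z_u$. By the Cauchy--Schwarz
inequality,
$$Z_u\le3\alpha^{-2}\|f\one_{\Omega_u}\|_2^2
\le3\alpha^{-2}\min\{|\Omega_u|,\|f\|_1\}.$$
Hence $|\Omega_u|\le2^{-u}\|f\|_1$ for $u\ge1$, and
$\sum_uZ_u\le6\alpha^{-2}\|f\|_1$.

For each chosen $(J',Q')$, let $I$ be $J'$ extended by $\lceil16|J'|/\ep\rceil$
points on each side. Our family consists of the pairs $(I,Q'+(a/v)\cdot\Gamma)$ with
$1\le v\le B^C$ and $a\in\{0,\dots,v-1\}^d$, where $C$ is as in (F2). The bound on
$\sum|I|$ holds if $C_0$ is large.

Suppose that $\sigma_N(x,\theta)>\ep$, and take $Q_0$ with $\theta_{Q_0}(x)=\theta$.
Some interval $J_0\subset[x-N,x+N]$ has $|\sum_{J_0}fe(Q_0)|>\ep N$. Let $2^k$ be the
largest power of two not exceeding $\max\{1,\ep N/4\}$. Apart from at most $\ep N/2$
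points, $J_0$ is a union of dyadic intervals of length $2^k$. One of them, say $J$,
therefore satisfies $|\E_Jfe(Q_0)|>\alpha$, and $|J|\ge\ep N/8$.

Since the process stopped at $J$, some chosen $(J',Q')$ has $J'\supset J$ and
$|\E_Je(Q_0-Q')|>1/B$. The associated interval $I$ contains $[x-N,x+N]$. Put
$x_0:=\min J-1$ and apply (F2) to $\theta_{Q_0-Q'}(x_0)$. Polynomials with
coefficients in $v^{-1}\Z$ are preserved by integer shifts. So some pair $(I,Q)$ of
the family has $\rho(\theta_{Q_0-Q}(x_0))\le B^C/|J|$. Since $|x-x_0|\le N+1$, the
conclusion follows from \eqref{shift} after enlarging $C_0$.
\end{proof}

\begin{lemma}\label{lem2}
Let $r\in(2,\infty)$, $b\in[2,\infty)$ and $\ep,\lambda\in(0,1)$. Let
$\D\subset\mathbb N$ be lacunary, and let $h:\Z\to\mathbb C$ have finite support and
satisfy $|h|\le1$. There are nonnegative functions $W,W'$ on $\Z$ with
$$\|W\|_b^b\ls\ep^{b/5}\|h\|_1,\qquad\|W'\|_b^b\ls\lambda^{b-1}\|h\|_1$$
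and the following properties.
\begin{enumerate}
\item[\rm(i)] Let $n\ge0$ and $M\in\mathbb N$. If $\sigma_Nh(x)\le\ep$ for all
integers $N\in(n,M]$, then the $V^r$ norm of $(a_Nh(x))_{N\in\D\cap(n,M]}$ is
$\ls W(x)+\ep$.
\item[\rm(ii)] If $\M h(x)\le\lambda$, then the $V^r$ norm of $(a_Nh(x))_{N\in\D}$ is
$\ls W'(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\eta:=\ep^{3/5}$ and $\delta:=4\ep/\eta$. Let $\E_k$ denote averaging on the
dyadic intervals of length $2^k$, and let $d_k:=\E_{k-1}h-\E_kh$, so that
$h=\sum_{k\ge1}d_k$. Call a dyadic interval of length at least two \emph{quiet} if
the means of $h$ on both its halves have modulus at most $\delta$. Let $d_k^\flat$ be
the restriction of $d_k$ to the quiet intervals of length $2^k$, and let
$h^\flat:=\sum_kd_k^\flat$.

Define $\Phi(z):=|z|^2$ for $|z|\le\delta$ and $\Phi(z):=2\delta|z|-\delta^2$
otherwise. This function is convex, and $0\le\Phi(z)\le2\delta|z|$. On a dyadic
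interval of length $2^k$, the sum of $\Phi(\E_{k-1}h)-\Phi(\E_kh)$ is nonnegative. If
the interval is quiet, this sum equals the sum of $|d_k|^2$. Telescoping gives, for
every dyadic $J$,
$$\sum_J|h^\flat-\E_Jh^\flat|^2\le2\delta\sum_J|h|,\qquad
\|h^\flat\|_2^2\le2\delta\|h\|_1.$$
In particular, the dyadic sharp function of $h^\flat$ is at most $(2\delta)^{1/2}$.
The sharp function inequality yields $\|h^\flat\|_b^b\ls\delta^{b/2}\|h\|_1$. Put
$$G_k:=\big(\M|d_k|^{3/2}\big)^{2/3},\qquad
W:=\|a_Nh^\flat\|_{V^r}+\M h^\flat+\eta^{1/3}\Big(\sum_kG_k^2\Big)^{1/2}.$$
The bound on $\|W\|_b$ follows from (F1) and the vector-valued maximal and square
function inequalities.

Now let $x,n,M$ be as in (i). There are $O(1)$ points $N\in\D\cap(n,M]$ with $N>M/4$,
and each has $|a_Nh(x)|\le\ep$. So we consider only $n<N\le M/4$. Choose $K$ with
$M/4<2^K\le M/2$ and write
\begin{equation}\label{split}
h=h^\flat+\E_K(h-h^\flat)+\sum_{k\le K}(d_k-d_k^\flat).
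\end{equation}
The first term contributes at most $W(x)$. The second is constant on each of at most
two intervals covering $(x,x+2^K]$, with values that are $\ls\ep+\M h^\flat(x)$. Its
averages have the form $c+c'(1-z/N)_+$ with $z\ge0$ fixed. They thus contribute
$\ls\ep+W(x)$.

For the last term, let $J$ be a dyadic interval of length $2^k$, $1\le k\le K$, that
meets $(x,x+N]$. Suppose first that $2^k\ge\eta N$. Then $J\subset[x-N',x+N']$ with
$N':=2\max\{N,2^k\}\in(n,M]$. The means of $h$ on the halves of $J$ have modulus at
most $2\ep N'/2^k\le\delta$. Thus $J$ is quiet and $d_k-d_k^\flat=0$ on $J$.

Suppose next that $2^k<\eta N$. Since $d_k-d_k^\flat$ has mean zero on $J$, only the
two intervals $J$ at the ends of $(x,x+N]$ contribute. On each of them $|d_k|$ is
constant, so $|d_k|\ls(N/2^k)^{2/3}G_k(x)$ there. The average of the last term in
\eqref{split} is therefore
$$\ls\sum_{2^k<\eta N}(2^k/N)^{1/3}G_k(x).$$
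By Young's inequality, the $\ell^2(\D)$ norm of this expression is $\ls W(x)$. This
proves (i).

(ii) Let $\mathcal J$ be the family of maximal dyadic intervals $J$ with
$\E_J|h|>10\lambda$. Let $h_0:=\E_Jh$ on each $J\in\mathcal J$ and $h_0:=h$
elsewhere. Then $|h_0|\le20\lambda$, $\|h_0\|_1\le\|h\|_1$ and
$\sum_{\mathcal J}|J|\le\|h\|_1/\lambda$.

If $\M h(x)\le\lambda$, then $\operatorname{dist}(x,J)\ge|J|$ for all
$J\in\mathcal J$. Hence $a_N(h-h_0)(x)=0$ unless $x+N$ lies in some
$J\in\mathcal J$. In that case its modulus is
$\ls\lambda|J|/N\ls\lambda\M\one_J(x)$. Each $J$ occurs for at most $\Lambda$ points
$N\in\D$. So we may take
$$W':=\|a_Nh_0\|_{V^r}+\lambda\Big(\sum_{J\in\mathcal J}(\M\one_J)^2\Big)^{1/2},$$
and use (F1) and the vector-valued maximal inequality.
\end{proof}

Let $(S^h)_{h\in\Z^d}$ act on $Y$. For a bounded Borel function $m$ on $\T^d$, the
spectral theorem defines an operator $m(S)$ on $L^2(Y)$. The function
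$e(h\cdot\theta)$ corresponds to $g\mapsto g\circ S^h$, and
\begin{equation}\label{spec}
\sum_j\|m_j(S)g\|_2^2\le\Big(\sup_\theta\sum_j|m_j(\theta)|^2\Big)\|g\|_2^2.
\end{equation}
For a finite set $\Theta\subset\T^d$, let $\rho(\theta,\Theta)$ be the distance from
$\theta$ to $\Theta$, and let $\Pi_t^\Theta$ be the projection with multiplier
$\one_{\{\rho(\theta,\Theta)\le t\}}$. The next lemma is a form of Bourgain's
multi-frequency inequality \cite{B2}. We prove it because we need anisotropic balls
and frequencies that are not separated.

\begin{lemma}\label{lem3}
Let $t$ run over a finite lacunary set, and let $g\in L^2(Y)$.
\begin{enumerate}
\item[\rm(i)] For $r\in(2,\infty)$ and $\xi\in\T^d$,
$\big\|\,\|\Pi_t^{\{\xi\}}g\|_{V^r}\big\|_2\ls\|g\|_2$.
\item[\rm(ii)] For $\tau>0$, $L\ge2$ and $\#\Theta\le L$,
$\|\sup_t|\Pi_t^\Theta g|\|_2\ls L^\tau\|g\|_2$.
\end{enumerate}
\end{lemma}

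\begin{proof}
Since $\rho<1$, we may assume that $t\le1$.

(i) Split $\T^d$ into $d$ sets according to the first index $j$ attaining the maximum
in $\rho(\theta-\xi)$, and split $g$ accordingly. On the $j$th set the multiplier is
$\one_{\{\|\phi\|\le t^j\}}$, where $\phi:=\theta_j-\xi_j$. With
$N:=\lceil t^{-j}\rceil$, it differs from $\frac1N\sum_{n=1}^Ne(n\phi)$ by
$O(\min\{\|\phi\|t^{-j},t^j\|\phi\|^{-1}\})$. This is square summable in $t$,
uniformly in $\phi$, so \eqref{spec} controls the difference. The averages
$\frac1N\sum_{n=1}^Ne(-n\xi_j)\,g\circ S_j^n$ are controlled by (F1) and
Calder\'on's transference principle.

(ii) For $2^{-k-1}<t\le2^{-k}$, the multiplier of
$\Pi_{2^{-k}}^\Theta-\Pi_t^\Theta$ is supported where
$2^{-k-1}<\rho(\theta,\Theta)\le2^{-k}$. By \eqref{spec} it suffices to treat
$\Pi_k:=\Pi_{2^{-k}}^\Theta$ for $0\le k\le k_*$, with $k_*$ arbitrary. Mark $k$ if
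$k=k_*$, or if $L^{-10}\le2^k\rho(\xi-\xi')\le L^{10}$ for some $\xi,\xi'\in\Theta$.
There are $O(L^3)$ marked indices. By (F3), they contribute $O(\log L)\|g\|_2$.

Let $[k_1,k_2]$ be a maximal run of unmarked indices. On this run,
$$\Pi_kg=\Pi_{k_2+1}g+\Pi_k(\Pi_{k_1}-\Pi_{k_2+1})g.$$
The functions $(\Pi_{k_1}-\Pi_{k_2+1})g$ for different runs are orthogonal. It is
thus enough to prove (ii) with $k$ restricted to one run.

Every distance between points of $\Theta$ is either less than $2^{-k_2}$ or greater
than $L^{10}2^{-k_1}$. Let $\Theta'=\{\xi_i\}$ be a maximal subset whose distances
are all of the second kind. The multiplier of $\Pi_k-\Pi_{2^{-k}}^{\Theta'}$ is
supported where $2^{-k}<\rho(\theta,\Theta')\le2^{1-k}$. By \eqref{spec} we may
replace $\Pi_kg$ by $\sum_iG_{k,i}$, where $G_{k,i}:=\Pi_{2^{-k}}^{\{\xi_i\}}g$. If
$\#\Theta'=1$, we apply (i). Otherwise $2^{k_1}>L^{10}$.

Put $H:=\lceil2^{k_1}L^{-2}\rceil$, and let $\E_h$ be the mean over
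$h\in\prod_{j=1}^d[1,H^j]$. For every such $h$,
$$\sum_{k,i}\|G_{k,i}\circ S^h-e(h\cdot\xi_i)G_{k,i}\|_2
\ls L\sum_{k\ge k_1}H2^{-k}\|g\|_2\ls\|g\|_2.$$
Since $S^h$ preserves the measure, it remains to bound
\begin{equation}\label{havg}
\int_Y\E_h\sup_k\Big|\sum_ie(h\cdot\xi_i)G_{k,i}(y)\Big|^2\,d\nu(y).
\end{equation}
For $i\ne i'$, summing a geometric series gives
$|\E_he(h\cdot(\xi_i-\xi_{i'}))|\le L^{-8}$. Hence, for every vector $c=(c_i)$ with
Euclidean norm $|c|$,
\begin{equation}\label{vec}
\E_h\Big|\sum_ie(h\cdot\xi_i)c_i\Big|^2\le2|c|^2,\qquad
\Big|\sum_ie(h\cdot\xi_i)c_i\Big|\le L^{1/2}|c|.
\end{equation}

Fix $y$ and $r>2$, and let $V(y)$ be the $V^r$ norm of the vector-valued sequence
$(G_{k,i}(y))_i$. Starting with $k_1$, select each index at which this vector has
moved by more than $L^{-1/2}V(y)$ since the last selected index. At most $1+L^{r/2}$
indices are selected. By \eqref{vec}, restricting the supremum in \eqref{havg} to
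them changes it by at most $V(y)$. Then (F3), \eqref{vec} and H\"older's inequality
show that the integrand is $\ls L^{r/2-1}(\log L)^2V(y)^2$. Finally, by Minkowski's
inequality and (i),
$$\|V\|_2^2\ls\sum_i\big\|\,\|G_{k,i}\|_{V^r}\big\|_2^2
\ls\sum_i\|G_{k_1,i}\|_2^2\le\|g\|_2^2.$$
Taking $r$ close to $2$ proves (ii).
\end{proof}

\subsection{$L^p(X)$ estimate for the return times operator $\RT$}\label{s22}

We transfer the problem to $\Z$ and write the averages as multipliers on the second
system. We then cut the scales at the thresholds $n_l(x,\theta)$. Each resulting
piece is estimated in Proposition \ref{prop}, which follows the proof.

\begin{proof}[Proof of Theorem \ref{thm2}]
By monotone convergence we may assume that $\D$ is finite. Then $\RT f(x)$ is a
seminorm of the finite sequence $(f(T^nx))_{1\le n\le\max\D}$, and so it is
measurable. By Calder\'on's transference principle, it suffices to take $X=\Z$ with
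counting measure, $Tx=x+1$, and $f$ of finite support. By Remark \ref{rem1},
$$A_N(f,g)(x,\cdot)=m_N(S)g,\qquad
m_N(\theta):=\frac1N\sum_{n=1}^Nf(x+n)e(\theta\cdot\Gamma(n)).$$
We suppress the dependence of $m_N$ on $x$. Note that
$|m_N(\theta)|\le\sigma_N(x,\theta)$.

Choose $\kappa\in(0,\frac1{40})$ with $(1-20\kappa)^{-1}<p<(10\kappa)^{-1}$. Put
$C_1:=C_0+1$, $C_2:=2C_1+1$ and $b:=(C_2+1)/\kappa$. Choose $r\in(2,3)$ and $s>3$
such that
\begin{equation}\label{par}
4C_2\Big(\frac12-\frac1r\Big)<\kappa,\qquad
\frac3s\Big(1+\frac{C_2}2\Big)\le\kappa.
\end{equation}
We claim that, for $|f|\le1$ and $0<\lambda\le\frac16$,
\begin{equation}\label{claim}
\#\{x:\ \M f(x)\le\lambda,\ \RT f(x)>C\lambda^{1-20\kappa}\}\ls\lambda\|f\|_1.
\end{equation}

Assume this for the moment, and let $|f|\le\one_F$. Combining \eqref{claim} with the
weak type $(1,1)$ bound for $\M$, and also applying \eqref{claim} to $\lambda f$, we
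obtain
$$\#\{\RT f>C\lambda^{1-20\kappa}\}\ls\lambda^{-1}|F|,\qquad
\#\{\RT f>C\lambda^{-20\kappa}\}\ls\lambda^2|F|.$$
Hence, for all $t>0$,
$$\#\{\RT f>t\}\ls|F|\min\{t^{-1/(1-20\kappa)},t^{-1/(10\kappa)}\}.$$
The theorem follows by interpolating these restricted weak type estimates.

To prove \eqref{claim}, choose $l_0\ge1$ with $3\lambda\le2^{-l_0}<6\lambda$. Let
$\PP_l$ be the union of the families of Lemma \ref{lem1} for
$\ep=2^{-1},\dots,2^{-l}$. Then
\begin{equation}\label{pack}
\sum_{(I,Q)\in\PP_l}|I|\le2^{C_1l}\|f\|_1.
\end{equation}
For each $l\ge l_0$, put $\ep:=2^{-l}$ and $L:=\ep^{-C_2}$, and discard the following
points:
\begin{enumerate}
\item[(a)] those lying in $I$ for more than $L$ pairs $(I,Q)\in\PP_{l+1}$;
\item[(b)] those at which $W>\ep^{1/5-\kappa}$ or $W'>\lambda\ep^{-\kappa}$, where
$W,W'$ are given by Lemma \ref{lem2} for $h=\one_Ife(Q)$ with some
$(I,Q)\in\PP_{l+1}$.
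\end{enumerate}
By \eqref{pack}, at most $\ep\|f\|_1$ points are of type (a). Since
$\lambda^{-1}<6/\ep$, Chebyshev's inequality shows that the number of type (b) is
$$\ls\ep^{\kappa b-1}\sum_{\PP_{l+1}}|I|\le\ep^{\kappa b-1-2C_1}\|f\|_1=\ep\|f\|_1.$$
In total, $O(\lambda\|f\|_1)$ points are discarded.

Fix a point $x$ that is not discarded and has $\M f(x)\le\lambda$. For an interval
$I\ni x$, let $M_I$ be the largest integer $M\ge0$ with $[x-M,x+M]\subset I$. Put
$n_{l_0}(x,\theta):=0$ and, for $l>l_0$,
\begin{equation}\label{nl}
n_l(x,\theta):=\max_{(I,Q)\in\PP_l,\ x\in I}
\min\Big\{M_I,\ \frac{2^{C_1l}}{\rho(\theta-\theta_Q(x))}\Big\},
\end{equation}
where an empty maximum is $0$. We write $n_l(\theta)$ for short. It is nondecreasing
in $l$, and
\begin{equation}\label{small}
N>n_l(\theta)\quad\Longrightarrow\quad\sigma_N(x,\theta)\le2^{-l}.
\end{equation}
For $l>l_0$ this is Lemma \ref{lem1}. For $l=l_0$ it follows from
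$\sigma_N(x,\theta)\le3\M f(x)$. Consequently,
$$m_N=\sum_{l\ge l_0}m_N^{(l)},\qquad
m_N^{(l)}(\theta):=m_N(\theta)\one_{\{n_l(\theta)<N\le n_{l+1}(\theta)\}},\qquad
|m_N^{(l)}|\le2^{-l}.$$
Indeed, if $N>n_l(\theta)$ for all $l$, then $m_N(\theta)=0$ by \eqref{small}.
Proposition \ref{prop} now gives
$$\RT f(x)\ls\sum_{l\ge l_0}\min\{2^{-l/5},\lambda\}2^{3\kappa l}
\le\lambda^{1-20\kappa}\sum_{l\ge l_0}2^{-\kappa l}\ls\lambda^{1-20\kappa}.$$
This proves \eqref{claim} and the theorem.
\end{proof}

\begin{proposition}\label{prop}
Let $x$ be as above, $l\ge l_0$ and $\ep=2^{-l}$. For every action $S$ of $\Z^d$ and
every $g\in L^2(Y)$,
$$\big\|\,\|m_N^{(l)}(S)g\|_{V^s}\big\|_2
\ls\min\{\ep^{1/5},\lambda\}\,\ep^{-3\kappa}\|g\|_2.$$
\end{proposition}

\begin{proof}
Assume that $\|g\|_2=1$, and put
$$\beta:=\min\{\ep^{1/5},\lambda\}\ep^{-\kappa},\qquad R:=2^{C_1(l+1)}.$$
Then $\ep^{1-\kappa}/6\le\beta\le1$. By (a), at most $L$ pairs
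$(I_i,Q_i)\in\PP_{l+1}$ have $x\in I_i$. If there are none, then $m_N^{(l)}=0$.
Otherwise, write $\xi_i:=\theta_{Q_i}(x)$ and $M_i:=M_{I_i}$. Partition $\T^d$ into
Borel sets $E_i$ such that
\begin{equation}\label{Ei}
n_{l+1}(\theta)=\min\{M_i,R/\rho(\theta-\xi_i)\},\quad\theta\in E_i.
\end{equation}

{\bf Step 1: freezing the phase.} For $N\in\D$, define
$$w_i(N):=m_N(\xi_i)\one_{\{n_l(\xi_i)<N\le M_i\}},\qquad
\omega_N(\theta):=\sum_iw_i(N)\one_{E_i}(\theta)
\one_{\{\rho(\theta-\xi_i)\le R/N\}}.$$
Let $h:=\one_{I_i}fe(Q_i)$. For $N\le M_i$ we have
$m_N(\xi_i)=e(-Q_i(x))a_Nh(x)$ and $\sigma_N(x,\xi_i)=\sigma_Nh(x)$. Also
$\M h(x)\le\lambda$. So \eqref{small}, Lemma \ref{lem2} and (b) give
\begin{equation}\label{w}
|w_i(N)|\le\ep,\qquad\|w_i\|_{V^r}\ls\beta,\qquad
\sup_\theta\|\omega_N(\theta)\|_{V^r}\ls\beta.
\end{equation}
We show that
\begin{equation}\label{err}
\sup_\theta\sum_{N\in\D}|m_N^{(l)}(\theta)-\omega_N(\theta)|^2\ls l\ep^2.
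\end{equation}
Let $\theta\in E_i$ and $\varrho:=\rho(\theta-\xi_i)$. Both multipliers are bounded
by $\ep$. By \eqref{Ei}, both vanish unless $N\le M_i$ and $N\varrho\le R$. There are
two remaining cases.

{\bf Case A}\quad $\ep<N\varrho\le R$. There are $O(l)$ such points $N\in\D$, so their
contribution to \eqref{err} is $O(l\ep^2)$.

{\bf Case B}\quad $N\varrho\le\ep$ and $N\le M_i$. Here
$|m_N(\theta)-m_N(\xi_i)|\ls N\varrho$, and the sum of the squares of these bounds is
$O(\ep^2)$. It remains to compare the conditions $N>n_l(\theta)$ and $N>n_l(\xi_i)$.
For $l=l_0$ both hold. Let $l>l_0$ and suppose that $N\le n_l(\theta)$. Some
$(I,Q)\in\PP_l$ then has $N\le M_I$ and $N\rho(\theta-\theta_Q(x))\le2^{C_1l}$. By
the triangle inequality, $N\rho(\xi_i-\theta_Q(x))\le2\cdot2^{C_1l}$, and so
$N\le2n_l(\xi_i)$. The same holds with $\theta$ and $\xi_i$ exchanged. The two
conditions therefore disagree only for $N$ in $(n_l(\xi_i),2n_l(\xi_i)]$ or
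$(n_l(\theta),2n_l(\theta)]$. These intervals contain $O(1)$ points of $\D$.

This proves \eqref{err}. By \eqref{spec}, the difference $m_N^{(l)}-\omega_N$
contributes $O(l^{1/2}\ep)=O(\beta)$ to the desired estimate. It remains to treat
$\omega_N$.

{\bf Step 2: a crude variational bound.} Let $g_i:=\one_{E_i}(S)g$. These functions
are orthogonal, so $\sum_i\|g_i\|_2\le L^{1/2}$. Moreover,
$$\omega_N(S)g=\sum_iw_i(N)\Pi_{R/N}^{\{\xi_i\}}g_i.$$
The $V^r$ norm is submultiplicative. Hence \eqref{w} and Lemma \ref{lem3}(i) give
\begin{equation}\label{crude}
\big\|\,\|\omega_N(S)g\|_{V^r}\big\|_2\ls L^{1/2}.
\end{equation}

{\bf Step 3: the maximal bound.} We show that
\begin{equation}\label{max}
\Big\|\sup_{N\in\D}|\omega_N(S)g|\Big\|_2\ls\beta\ep^{-\kappa}.
\end{equation}
Let $N_1:=\min\D$. Given $N_j$, let $N_{j+1}$ be the least $N\in\D$ with $N>N_j$ such
that, for some $i$,
$$|w_i(N)-w_i(N_j)|>1/L\qquad\text{or}\qquad N_j\le M_i<N.$$
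By \eqref{w}, each $i$ is responsible for $O(L^3)$ of these choices. So we obtain
$N_1<\dots<N_K$ with $K\ls L^4$. Put $N_{K+1}:=\infty$. By (F3), \eqref{spec},
\eqref{w}, H\"older's inequality and \eqref{par},
\begin{equation}\label{marks}
\Big\|\max_j|\omega_{N_j}(S)g|\Big\|_2
\ls\beta K^{1/2-1/r}\log(2K)\ls\beta\ep^{-\kappa}.
\end{equation}

For $N\in\D\cap[N_j,N_{j+1})$, let $\omega'_N$ be obtained from $\omega_N$ by
replacing each $w_i(N)$ with $w_i(N_j)$. Lemma \ref{lem3}(i) gives
\begin{equation}\label{step}
\Big\|\sup_N|(\omega_N-\omega'_N)(S)g|\Big\|_2
\ls L^{-1}\sum_i\|g_i\|_2\le L^{-1/2}\le\ep.
\end{equation}
For these $N$, the conditions $N\le M_i$ and $N_j\le M_i$ are equivalent. With
$\Theta_j:=\{\xi_i:\ M_i\ge N_j\}$, it follows from \eqref{nl} and \eqref{Ei} that
$$\{N\le n_{l+1}(\theta)\}=\{\rho(\theta,\Theta_j)\le R/N\},\qquad
\omega'_N=\omega_{N_j}\one_{\{N\le n_{l+1}\}}.$$
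Also, $\omega_{N_j}$ vanishes where $n_{l+1}<N_j$. Therefore
$$\omega'_N(S)g=\omega_{N_j}(S)g-\widetilde g_j
+\Pi_{R/N}^{\Theta_j}\widetilde g_j,\qquad
\widetilde g_j:=\big(\omega_{N_j}\one_{\{N_j\le n_{l+1}<N_{j+1}\}}\big)(S)g.$$
The multipliers defining the $\widetilde g_j$ have disjoint supports and are bounded
by $\ep$. Thus $\sum_j\|\widetilde g_j\|_2^2\le\ep^2$. Applying Lemma \ref{lem3}(ii)
with $\tau=\kappa/C_2$, we obtain
$$\sum_j\Big\|\,|\widetilde g_j|
+\sup_N|\Pi_{R/N}^{\Theta_j}\widetilde g_j|\,\Big\|_2^2\ls\ep^{2-2\kappa}.$$
Together with \eqref{marks} and \eqref{step}, this proves \eqref{max}.

{\bf Step 4: interpolation.} Since $r<3<s$, every sequence satisfies
$$\|c_N\|_{V^s}\ls\big(\sup_N|c_N|\big)^{1-3/s}\|c_N\|_{V^r}^{3/s}.$$
By H\"older's inequality, \eqref{crude}, \eqref{max}, the bound $\beta\ge\ep/6$ and
\eqref{par},
$$\big\|\,\|\omega_N(S)g\|_{V^s}\big\|_2
\ls\beta\ep^{-\kappa}\big(\ep^{-1}L^{1/2}\big)^{3/s}\le\beta\ep^{-2\kappa}.$$
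This is the required estimate.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Theorem \ref{thm2} gives convergence along lacunary sequences for $g\in L^2(Y)$.
Positivity will extend this to the full sequence. To reach $q<2$, we first need a
maximal inequality.

\subsection{Maximal estimate for the averages $A_N$}\label{s31}

Define
$$\RT_q^*f(x):=\sup\Big\|\sup_{N\in\mathbb N}|A_N(f,g)(x,\cdot)|\Big\|_{L^q(Y)},$$
where the supremum is as in \eqref{RT}, but with $\|g\|_{L^q(Y)}\le1$. This function
is measurable, being an increasing limit of seminorms of finite sequences. We use the
polynomial maximal theorem \cite{B2,MT}: for $q\in(1,\infty)$ and every action of
$\Z^d$,
\begin{equation}\label{bour}
\Big\|\sup_N\frac1N\sum_{n=1}^N|g\circ S^{\Gamma(n)}|\Big\|_{L^q(Y)}
\le C(q,d)\|g\|_{L^q(Y)}.
\end{equation}

\begin{theorem}\label{thm3}
Let $p\in(1,\infty]$ and $q\in(1,2]$ satisfy $\frac1p+\frac2q<2$. Then
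$$\|\RT_q^*f\|_{L^p(X)}\le C(p,q,d)\|f\|_{L^p(X)}.$$
\end{theorem}

\begin{proof}
For $p=\infty$ this follows from \eqref{bour}, so let $p<\infty$. If
$N\le2^j<2N$, then $|A_N(f,g)|\le2A_{2^j}(|f|,|g|)$. Thus the case $q=2$ follows from
Theorem \ref{thm2}, with $\D$ the set of powers of two.

Let $q<2$. For $q_1\in(1,q)$, define $\vartheta$ by
$\frac1q=\frac\vartheta2+\frac{1-\vartheta}{q_1}$. As $q_1$ decreases to $1$,
$\vartheta$ tends to $2-\frac2q>\frac1p$. Fix $q_1$ with $p\vartheta>1$, and let
$|f|\le\one_F$. For fixed $x$ and a fixed second system, interpolate in $g$ between
$L^2(Y)$ and $L^{q_1}(Y)$, using \eqref{bour} at the latter exponent. This gives
$$\RT_q^*f(x)\ls(\RT_2^*f(x))^\vartheta.$$
By the case $q=2$, we get $\|\RT_q^*f\|_{L^{p_1}(X)}\ls\mu(F)^{1/p_1}$ for every
finite $p_1>1/\vartheta$. Interpolating between two such exponents on either side of
$p$ proves the theorem.
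\end{proof}

\subsection{Pointwise convergence of the averages $A_N$}\label{s32}

\begin{proof}[Proof of Theorem \ref{thm1}]
By linearity we may assume that $f\ge0$. For $j\in\mathbb N$, let
$$\D_j:=\{\lfloor(1+1/j)^i\rfloor:\ i\in\mathbb N\}.$$
Let $X_0$ be the set of points $x$ at which the following countably many quantities
are finite:
\begin{enumerate}
\item[(i)] $\RT f(x)$, for every $d$ and every $\D=\D_j$, with
$s=s(\min\{p,2\},d)$;
\item[(ii)] $\RT_{q_0}^*f(x)$, for every $d$ and every rational $q_0\in(1,2]$ with
$\frac1p+\frac2{q_0}<2$.
\end{enumerate}
By Theorems \ref{thm2} and \ref{thm3}, $X_0$ has full measure. Fix $x\in X_0$, a
second system and the polynomials.

First let $g\in L^2(Y)$ be nonnegative. For almost every $y$, the averages
$A_N:=A_N(f,g)(x,y)$ have finite $s$-variation on every $\D_j$. They therefore have a
finite limit $\alpha_j$ along $\D_j$. Since $NA_N$ is nondecreasing in $N$,
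$$\frac{\alpha_j}{1+1/j}\le\liminf_{N\to\infty}A_N
\le\limsup_{N\to\infty}A_N\le(1+1/j)\alpha_j.$$
Letting $j\to\infty$ shows that $A_N$ converges. By linearity, this holds for every
$g\in L^2(Y)$.

Now let $g\in L^q(Y)$ with $\frac1p+\frac2q<2$. Choose $q_0\le q$ as in (ii). Since
$Y$ is a probability space, $g\in L^{q_0}(Y)$. For every $g'\in L^2(Y)$, the
convergence just proved gives
$$\Big\|\limsup_{N,N'\to\infty}|A_N(f,g)(x,\cdot)-A_{N'}(f,g)(x,\cdot)|
\Big\|_{L^{q_0}(Y)}\le2\RT_{q_0}^*f(x)\|g-g'\|_{L^{q_0}(Y)}.$$
The right-hand side can be made arbitrarily small. Hence $A_N(f,g)(x,y)$ converges
for almost every $y$.
\end{proof}

\end{document}
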